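\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Soc}{Soc}
\DeclareMathOperator{\coker}{Coker}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\h}{h}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\chr}{char}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\lotimes}{\otimes^{\mathbf L}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{innercustomtheorem}{Theorem}
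\newenvironment{customtheorem}[1]
 {\renewcommand\theinnercustomtheorem{#1}\innercustomtheorem}{\endinnercustomtheorem}
\newtheorem{innercustomcorollary}{Corollary}
\newenvironment{customcorollary}[1]
 {\renewcommand\theinnercustomcorollary{#1}\innercustomcorollary}{\endinnercustomcorollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{para}[theorem]{}
\numberwithin{equation}{section}

\title[Exact Koszul cycles and vanishing of Tor]{Exact Koszul cycles, vanishing of Tor, and applications to tensor powers of modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given nonfree modules $M_1,\dots,M_r$ over a commutative Artinian local ring, consider the exponents $a\in\bN^r$ for which $a_1$ copies of $M_1$, $a_2$ copies of $M_2$, and so on, are strongly Tor-independent. By a theorem of Gerko, they form a finite order ideal. We prove that in characteristic zero there is no other restriction, even over Gorenstein rings. In particular, for every $m$, in characteristic zero or larger than $m$, there is a nonfree module over an Artinian Gorenstein ring whose first $m$ derived tensor powers have no higher homology. Thus Tor-persistence fails, and so does its analogue for any fixed number of factors. The proof rests on a construction, in every odd degree and every characteristic, of a cycle in a Koszul complex such that twisting the differential by this cycle makes the complex exact.
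\end{abstract}

\maketitle

\section{Introduction}

\begin{setup}\label{setup}
All rings are commutative Noetherian and all modules are finitely generated, unless stated otherwise. We fix an algebraically closed field $k$. Local $k$-algebras have residue field $k$, and unadorned tensor products are taken over $k$.
\end{setup}

This article asks how much vanishing of Tor a nonfree module can have against itself and its own tensor powers. The question comes from two conjectures which predict that vanishing of self-extensions forces freeness.

\begin{conjecture}[Auslander--Reiten \cite{AR75}]\label{ARC}
If $\Ext^i_R(M,M\oplus R)=0$ for every $i\ge1$, then the $R$-module $M$ is projective.
\end{conjecture}

\begin{conjecture}[Tachikawa; see \cite{ABS05}]\label{TC}
Let $R$ be a Cohen--Macaulay local ring with canonical module $\omega$. If $\Ext^i_R(\omega,R)=0$ for every $i\ge1$, then $\omega$ is free.
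\end{conjecture}

Dey and Ghosh \cite{DG} prove Conjecture~\ref{ARC} when $\Hom_R(M,R)$ has finite projective dimension, and when $M$ has finite G-dimension and $\Hom_R(M,M)$ has finite projective dimension. They point out that removing the hypothesis on G-dimension would settle Conjecture~\ref{TC}. For noncommutative Artin algebras, Conjecture~\ref{ARC} has been disproved \cite{OAI}. Also, the single condition $\Ext^1_R(\omega,R)=0$ does not force a commutative Artinian ring to be Gorenstein \cite{BM}.

Over an Artinian ring, $\Ext^i_R(\omega,R)$ is Matlis dual to $\Tor_i^R(\omega,\omega)$. So the Artinian case of Conjecture~\ref{TC} would follow from a positive answer to the next question. It originates in work of \c{S}ega \cite{Se11}, and was posed by Avramov, Iyengar, Nasseh and Sather-Wagstaff, who call a ring with this property \emph{Tor-persistent}.

\begin{question}\cite{AINS}\label{ques:TP}
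If $\Tor_i^R(M,M)=0$ for $i\gg0$, must $M$ have finite projective dimension?
\end{question}

The answer is positive over complete intersections \cite{AB00}, over Golod rings, rings of codepth at most three and Gorenstein rings of codepth four \cite{AINS}, and over local rings with $\fm^3=0$ \cite{LMS}.

Question~\ref{ques:TP} is the first case of a wider problem. For modules $M_1,\dots,M_r$ and $a\in\bN^r$, write $\mathbf M^{a}$ for the derived tensor product over $R$ of $a_1$ copies of $M_1$, $a_2$ copies of $M_2$, and so on. Define
\[
\Delta(M_1,\dots,M_r):=\{a\in\bN^r : H_i(\mathbf M^{b})=0\text{ for all } i\ge1\text{ and all } b\le a\}.
\]
This is the set of exponents giving a strongly Tor-independent family in the sense of Gerko \cite{Ge04}. It is an order ideal, that is, it is closed under decreasing coordinates, and it contains the unit vectors. Gerko proved that $s$ nonfree strongly Tor-independent modules over an Artinian local ring $(R,\fm)$ can exist only if $\fm^s\ne0$. Hence $\Delta(M_1,\dots,M_r)$ is finite when $R$ is Artinian local and no $M_i$ is free. If $R$ is also Tor-persistent, then all coordinates of its elements are $0$ or $1$. Our main result determines the possible sets in characteristic zero: every finite order ideal containing the unit vectors occurs.

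\begin{customtheorem}{\ref{thm:main}}
Let $\Delta\subset\bN^r$ be a finite order ideal containing the unit vectors. Let $\ell$ be the largest coordinate of an element of $\Delta$, and assume that $\chr k=0$ or $\chr k>\ell$. Then there are an Artinian Gorenstein local $k$-algebra $R$ and nonfree $R$-modules $M_1,\dots,M_r$, with minimal free resolutions of period two, such that:
\begin{enumerate}[\rm(1)]
\item if $a\in\Delta$, then $H_i(\mathbf M^a)=0$ for all $i\ge1$;
\item if $a\notin\Delta$, then $H_i(\mathbf M^a)\neq0$ for infinitely many $i$.
\end{enumerate}
\end{customtheorem}

The case $r=1$ reads as follows, where $(-)^*:=\Hom_R(-,R)$ and tensor powers are taken over $R$.

\begin{customcorollary}{\ref{cor:powers}}
Let $m\ge2$, and assume that $\chr k=0$ or $\chr k>m$. There are an Artinian Gorenstein local $k$-algebra $R$ and a nonfree $R$-module $M$ such that
\[
\Tor_i^R(M,M^{\otimes j})=0=\Ext^i_R\big(M,(M^{\otimes j})^*\big)\quad\text{for all } i\ge1\text{ and } 0\le j<m.
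\]
\end{customcorollary}

Taking $m=2$ answers Question~\ref{ques:TP} negatively in every characteristic other than two. In characteristic zero, the question cannot be repaired by requiring any fixed number of tensor powers to have no higher homology. We stress that our results do not decide Conjecture~\ref{ARC} or Conjecture~\ref{TC}. The rings we construct are Gorenstein, and the modules are periodic, so they have self-extensions.

The rings come from the following theorem, which holds in all characteristics.

\begin{customtheorem}{\ref{thm:exact}}
For every odd $d\ge1$, there are an Artinian Gorenstein local $k$-algebra $(R,\fm)$, a Koszul complex $(K,\partial)$ on a sequence in $\fm$, and a cycle $\xi\in\fm K_d$ such that the differential $\partial+\xi$ on $K$ has no homology.
\end{customtheorem}

Cycles of degree one with this property are familiar from complete intersections, through Tate's construction \cite{Ta57} and the theory of support varieties \cite{AB00}. A cycle of degree $2w-1$ behaves like a cohomological operator of weight $w$. The tensor product of modules then corresponds to addition in a weighted affine space, and Newton's identities for the curve $t\mapsto(t,t^2,\dots,t^m)$ give Corollary~\ref{cor:powers}. Theorem~\ref{thm:exact} also yields periodic Betti sequences of every even period at least four; see Corollary~\ref{cor:betti}.

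To prove Theorem~\ref{thm:exact}, we start with a ring whose twisted Koszul homology lies in its socle. We cancel that homology against modules whose homology is detected on their generators. Modules with pure resolutions supply the required dimensions, and the theory of noncommutative rank supplies the cancelling maps.

Section~\ref{sec:prel} collects notation and the results we quote. Section~\ref{sec:cancel} proves a cancellation statement in linear algebra, and Section~\ref{sec:poly} solves the numerical problem behind its hypothesis. Section~\ref{sec:top} constructs the modules to be cancelled. Theorem~\ref{thm:exact} is proved in Section~\ref{sec:exact}, and the applications are in Section~\ref{sec:app}.

\section{Preliminaries}\label{sec:prel}

\begin{para}\label{para:koszul}
Let $e_I$, for $I\subseteq\{1,\dots,n\}$, be the standard basis of $\Lambda(k^n)$, and let $\partial_i$ be contraction with the $i$th dual basis vector. The Koszul complex on elements $x_1,\dots,x_n\in\fm$ of a local $k$-algebra $(R,\fm)$ is $K=R\otimes\Lambda(k^n)$, with $\partial=\sum x_i\partial_i$. We identify an element of $K$ with left multiplication by it. If $\xi\in K_d$ is a cycle and $d$ is odd, then $(\partial+\xi)^2=0$, and $\partial+\xi$ has degree $-1$ modulo $d+1$. We call $\xi$ \emph{exact} if $\xi\in\fm K$ and $\partial+\xi$ has no homology.

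Conjugation by $e_I\mapsto\lambda^{|I|}e_I$ turns $\partial+\xi$ into $\lambda^{-1}(\partial+\lambda^{d+1}\xi)$. So every nonzero scalar multiple of an exact cycle is exact.
\end{para}

\begin{para}\label{para:pure}
For all integers $d_0<\dots<d_n$, there is a nonzero graded module of finite length over $k[x_1,\dots,x_n]$ whose minimal free resolution has its $j$th term generated in degree $d_j$ \cite[Thm.~0.1]{ES09}. Its Betti numbers $\beta_j$ are proportional to $\prod_{l\ne j}|d_l-d_j|^{-1}$ \cite{HK84}.
\end{para}

\begin{para}\label{para:blowup}
Let $V,V'$ be vector spaces of the same finite dimension, and let $\mathcal M\subseteq\Hom_k(V,V')$ be a subspace. Suppose that $\dim\mathcal MX\ge\dim X$ for every subspace $X\subseteq V$. Then $\mathcal M\otimes\End_k(k^r)$ contains an invertible map for some $r\ge1$; see \cite{IQS18,DM17}.
\end{para}

\begin{para}\label{para:polya}
Let $\alpha\in\bR[u]$ be positive on $[0,1]$. For all large $n$, the coefficients of $1,z,\dots,z^n$ in the polynomial $(1+z)^n\alpha(1/(1+z))$ are positive. This is P\'olya's theorem for binary forms \cite[\S2.24]{HLP}.
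\end{para}

The first lemma is a form of the usual Harder--Narasimhan argument.

\begin{lemma}\label{lem:average}
Let $E$ be an irreducible representation of a finite group $\Gamma$, and let $Y$ be a finite-dimensional space with trivial action. For subspaces $\tau\subseteq Y\otimes E$ and $S\subseteq E$,
\[
\sum_{\gamma\in\Gamma}\dim\big(\gamma\tau\cap(Y\otimes S)\big)\le|\Gamma|\,\frac{\dim\tau\cdot\dim S}{\dim E}.
\]
\end{lemma}

\begin{proof}
Let $f(S)$ be the left side minus the right side. Then $f$ is $\Gamma$-invariant, and $f(S+S')+f(S\cap S')\ge f(S)+f(S')$. So the subspaces maximizing $f$ are closed under sums, and the largest one is $\Gamma$-stable. It is therefore $0$ or $E$, and $f(0)=f(E)=0$.
\end{proof}

\begin{lemma}\label{lem:fibres}
Let $S=k[t_1,\dots,t_s]$ with $\deg t_j=2$. Let $C$ be a finite free graded $S$-module with an $S$-linear differential of degree one. Then $H(C)$ is finite-dimensional if and only if the fibre of $C$ at every nonzero point of $k^s$ has no homology.
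\end{lemma}

\begin{proof}
The graded $S$-module $H(C)$ is finitely generated, so it is finite-dimensional exactly when its support is contained in the origin. Let $\mathfrak n$ be a maximal ideal. If $C_{\mathfrak n}$ has no homology, then neither does $C/\mathfrak nC$, because $\mathfrak n$ is generated by a regular sequence. Conversely, if $C/\mathfrak nC$ has no homology, lift a contracting homotopy to an endomorphism $g$ of $C_{\mathfrak n}$. Then $Dg+gD$, where $D$ is the differential, is invertible and induces zero on homology. Hence $H(C)_{\mathfrak n}=0$.
\end{proof}

\section{Stable subspaces and cancellation}\label{sec:cancel}

From here to the proof of Theorem~\ref{thm:exact}, we fix an odd integer $d\ge3$ and put $N:=d+1$. For a finite-dimensional $\bZ/N$-graded vector space $X$, set
\[
[X]:=\sum_j(\dim X_j)z^j\in P:=\bZ[z]/(z^N-1).
\]

\begin{para}\label{para:admissible}
In this section, $W$ is a finite-dimensional $\bZ/N$-graded space with all $W_j\ne0$, and $\cL$ is a space of operators of degree $-1$ on $W$. We assume that $\cL W=W$ and that no nonzero vector is killed by all of $\cL$. For finite-dimensional spaces $Y,U$ placed in degree zero, we call a map $Y\otimes W\to U\otimes W$ \emph{admissible} if it lies in $\Hom_k(Y,U)\otimes\cL$.
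\end{para}

\begin{definition}
Let $m\ge1$. A graded subspace $\tau_0\subseteq Y_0\otimes W$ is \emph{stable of slope $m$} if $[\tau_0]=mz[W]$ and
\[
\dim\big(\tau_0\cap(Y_0\otimes S)\big)<m\dim\cL S
\]
for every $j$ and every subspace $0\ne S\subsetneq W_{j}$.
\end{definition}

One stable subspace suffices to cancel any two spaces of matching dimensions. The use of Schur complements below is the linearization trick of universal localization; compare \cite{Sc85}.

\begin{proposition}\label{prop:cancel}
Let $\tau_0\subseteq Y_0\otimes W$ be stable of slope $m$. Let $\tau\subseteq Y\otimes W$ be a graded subspace, and let $\pi\colon U\otimes W\to\sigma$ be a graded surjection with $[\tau]=z[\sigma]$. Then there are $r\ge1$ and an admissible map
\[
\varphi\colon(Y\oplus Y_0^{r})\otimes W\longrightarrow(U\oplus k^{mr})\otimes W
\]
such that $(\pi\oplus1)\varphi$ restricts to a bijection $\tau\oplus\tau_0^{r}\to\sigma\oplus W^{mr}$.
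\end{proposition}

\begin{proof}
\emph{Step 1.} Call a bijection $\psi\colon\tau_0^r\to W^{mr}$ \emph{cancelling} if it is the restriction of an admissible map. We show that one exists.

Fix $j$, and let $\mathcal M$ be the space of restrictions of admissible maps to $(\tau_0)_{j+1}\to W_j^m$. Given $X\subseteq(\tau_0)_{j+1}$, let $S\subseteq W_{j+1}$ be the smallest subspace with $X\subseteq Y_0\otimes S$. Then $\mathcal MX=(\cL S)^m$, whose dimension is at least $\dim X$ by stability. By \ref{para:blowup}, some admissible map $\tau_0^{r_j}\to W^{mr_j}$ is bijective in source degree $j+1$. The same then holds for every multiple of $r_j$. For $r=\prod r_j$, bijectivity in each degree is a nonempty open condition on the vector space of admissible maps. So a cancelling map exists.

\emph{Step 2.} Let $\cG$ be the span of the operators $(\lambda\otimes1)\psi^{-1}(\iota\otimes1)$ on $W$. Here $\psi$ runs over all cancelling maps, for all $r$, and $\iota\colon k\to k^{mr}$ and $\lambda\colon Y_0^r\to k$ are linear. These operators have degree $1$. If $\psi,\psi'$ are cancelling and $E\in\cL$, then so is
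\[
\begin{pmatrix}\psi&-\iota\lambda'\otimes E\\0&\psi'\end{pmatrix},
\]
and the upper right block of its inverse is $\psi^{-1}(\iota\lambda'\otimes E)\psi'^{-1}$. Thus $\cG\cL\cG\subseteq\cG$, and $\mathcal A:=k+\cL\cG$ is an algebra.

We claim that $\mathcal A$ acts irreducibly on each $W_j$. Let $0\ne S\subseteq W_j$ be invariant, and put $S':=\cG S$. For a cancelling map $\psi$, the space $\psi^{-1}(S^{mr})$ lies in $(\tau_0\cap(Y_0\otimes S'))^r$. Hence
\[
\dim\big(\tau_0\cap(Y_0\otimes S')\big)\ge m\dim S\ge m\dim\cL S'.
\]
In particular $S'\ne0$, and stability forces $S'=W_{j+1}$. So $S\supseteq\cL W_{j+1}=W_j$, proving the claim.

By Burnside's theorem, $\mathcal A$ restricts onto $\End_k(W_j)$. No nonzero vector is killed by $\cL$. Therefore $\mathcal A\cL=\cL+\cL\cG\cL$ restricts onto $\Hom_k(W_{j+1},W_j)$.

\emph{Step 3.} By Step 2, for each $j$ there is $\Theta\in\Hom_k(Y,U)\otimes\mathcal A\cL$ such that $\pi\Theta\colon\tau_{j+1}\to\sigma_j$ is bijective. A general $\Theta$ has this property for all $j$. Every such $\Theta$ can be written as $\varphi_0-\varphi_2\psi^{-1}\varphi_1$, with $\psi$ cancelling and the $\varphi_i$ admissible. Indeed, this is clear for the spanning elements, and sums are obtained by taking direct sums of cancelling maps. Extend $\psi$ to an admissible map and put
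\[
\varphi:=\begin{pmatrix}\varphi_0&\varphi_2\\ \varphi_1&\psi\end{pmatrix}.
\]
The Schur complement of $\psi$ in the restriction of $(\pi\oplus1)\varphi$ is the bijection $\pi\Theta|_\tau$.
\end{proof}

\section{Balanced polynomials}\label{sec:poly}

In the application, $\cL$ will lower exterior degree by $1$ or raise it by $d$. The next definition describes a positive flow along these two kinds of moves.

\begin{definition}\label{defn:balanced}
Let $n>N$. A polynomial $T\in\bR[z]$ is \emph{$n$-balanced} if
\[
T=zA+A'\quad\text{and}\quad(1+z)^n=A+z^dA',
\]
where $A=\sum_{l=0}^{n-1}A_lz^l$ and $A'=\sum_{l=0}^{n-d}A'_lz^l$, and all these coefficients are positive.
\end{definition}

\begin{para}\label{para:open}
An $n$-balanced polynomial has degree $n$ and is congruent to $z(1+z)^n$ modulo $z^N-1$. Conversely, suppose that $T$ has degree at most $n$ and satisfies this congruence. The two equations then have the unique solution
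\[
A'=\frac{z(1+z)^n-T}{z^N-1},\qquad A=(1+z)^n-z^dA',
\]
with $\deg A'=n-d$ and $\deg A<n$. So being $n$-balanced is an open condition on such $T$.
\end{para}

\begin{lemma}\label{lem:balanced}
There are real numbers $t_0,\dots,t_\rho\ge0$, with $\rho\ge d-1$ and $t_0,\dots,t_{d-1}>0$, such that $\sum_rt_r(1+z)^{n-r}$ is $n$-balanced for all large $n$.
\end{lemma}

\begin{proof}
Put $v:=1-u$. The polynomial $u^N-v^N$ has degree $d$. Its roots are simple, and they are the numbers $u_\zeta:=1/(1+\zeta)$ with $\zeta^N=1$ and $\zeta\ne-1$. The only real root is $1/2$, which has the smallest modulus. Two distinct roots of equal modulus are conjugate.

Call $p\in\bR[u]$ \emph{good} if its coefficients are nonnegative, those of $1,\dots,u^{d-1}$ are positive, $p(1/2)=1$, and
\begin{equation}\label{eq:good}
\frac{u^d-v^dp}{u-1/2}>0\quad\text{on }[0,1].
\end{equation}
It suffices to find a good $p=\sum t_ru^r$ with $p(u_\zeta)=\zeta$ at every root. Indeed, in that case
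\[
\alpha:=\frac{u^d-v^dp}{u^N-v^N}\quad\text{and}\quad\beta:=\frac{up-v}{u^N-v^N}
\]
are polynomials. Both are positive on $[0,1]$: for $\alpha$ use \eqref{eq:good}, and for $\beta$ note that $up-v$ has positive derivative there. They satisfy $p=v\alpha+u^d\beta$ and $1=u\alpha+v^d\beta$. Now substitute $u=1/(1+z)$, multiply by $(1+z)^n$, and apply \ref{para:polya} to $A=(1+z)^{n-1}\alpha$ and $A'=(1+z)^{n-d}\beta$.

\emph{Roots of modulus less than one.} Let $\eta$ be the Taylor polynomial of $v^{-N-1}$ at $u=0$ of degree $d-1$, so that $\eta\ge1$ on $[0,1]$. Consider the power series
\[
p_\infty:=(u/v)^d-\varepsilon(u^N-v^N)\eta .
\]
It is congruent to $\varepsilon/v$ modulo $u^d$, so all its coefficients are positive for small $\varepsilon>0$. Also $p_\infty(u_\zeta)=\zeta$ whenever $|u_\zeta|<1$.

Let $f_j$ be the part of $p_\infty$ of degree larger than $j$. Let $q_j$ be the real polynomial of degree less than $d$ that agrees with $f_j$ at the roots of modulus less than one and vanishes at the other roots. Then $q_j\to0$ as $j\to\infty$. The polynomial $p:=p_\infty-f_j+q_j$ has the required values at the roots of modulus less than one. On $[0,1)$ it satisfies
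\[
u^d-v^dp=v^d\big(\varepsilon(u^N-v^N)\eta+f_j-q_j\big).
\]
On $[0,2/3]$, the function $f_j-q_j$ vanishes at $1/2$ and tends to zero in the $C^1$ norm. On $[2/3,1)$ we have $f_j\ge0$. At $u=1$ we have $u^d-v^dp=1$. Hence $p$ is good for large $j$.

\emph{The remaining roots.} We treat them in order of increasing modulus. Let $|u_\zeta|\ge1$, and let $p$ be good, with the required values at all roots of smaller modulus. The number $u_\zeta/|u_\zeta|$ is a nonreal $2N$th root of unity, so its powers span $\mathbb C$ with nonnegative coefficients. For each $j$, we can therefore choose a nonnegative combination $\delta_j$ of $u^j,\dots,u^{j+2N-1}$, with coefficients $O(|u_\zeta|^{-j})$, such that $\delta_j(u_\zeta)=\zeta-p(u_\zeta)$.

As $j\to\infty$, the values of $\delta_j$ at roots of smaller modulus tend to zero. Moreover $v^d\delta_j\to0$ in $C^1[0,1]$, because the $C^1$ norm of $v^du^j$ is $O(j^{1-d})$. Let $q_j$ be the real polynomial of degree less than $d$ that agrees with $\delta_j$ at the roots of smaller modulus and vanishes at the others. For large $j$, the polynomial $p+\delta_j-q_j$ is good. It has the required values at $u_\zeta$, at its conjugate, and at all roots of smaller modulus.
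\end{proof}

\section{Modules of top type}\label{sec:top}

We first describe the one operation by which all our modules are assembled.

\begin{para}\label{para:glue}
Let $(W,\cL)$ be as in \ref{para:admissible}, and let $E_1,\dots,E_s$ be a basis of $\cL$. Let $\cO=k[y_1,\dots,y_s]/I$ with $I\subseteq(y_1,\dots,y_s)^2$, and put $\fm=(y_1,\dots,y_s)\cO$. Suppose that $D:=\sum y_i\otimes E_i$ satisfies $D^2=0$. For an $\cO$-module $M$ killed by a power of $\fm$, set $\h(M):=H(M\otimes W,D)$.

We say that $M$ is of \emph{top type} if the natural map $\h(M)\to(M/\fm M)\otimes W$ is injective. In that case we denote its image by $\tau(M)$.

Let $M'$ be a second such module, and let $\varphi=\sum\varphi_i\otimes E_i$ be an admissible map from $(M/\fm M)\otimes W$ to $\Soc(M')\otimes W$. The formula
\[
y_i\cdot(m',m):=(y_im'+\varphi_i(\overline m),\,y_im)
\]
makes $M'\oplus M$ an $\cO$-module, because monomials of degree at least two act as they do on the direct sum. We call this extension of $M$ by $M'$ the module \emph{glued along $\varphi$}. Its connecting map $\h(M)\to\h(M')$ is induced by $\varphi$.
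\end{para}

\begin{para}\label{para:B}
Fix $n>\max\{N,2\rho\}$ for which Lemma~\ref{lem:balanced} holds. Let $W':=\Lambda(k^n)$, graded modulo $N$, and put $w:=(1+z)^n$. Let $\cL'$ be spanned by the $\partial_i$ and the $e_J$ with $|J|=d$. The hypotheses of \ref{para:admissible} hold. Set $Q:=k[x_1,\dots,x_n]$, and
\[
B:=Q[c_J: |J|=d]/(x_ic_J,\ c_Jc_{J'}),\qquad D':=\sum x_i\partial_i+\sum c_Je_J .
\]
Then $D'^2=0$. We regard $Q$-modules as $B$-modules killed by the $c_J$.

For a $B$-module $G$ of top type, filter $(G/\fm G)\otimes W'$ by the subspaces of exterior degree at most $l$, and put
\[
T_G:=\sum_{l=0}^n\dim(\gr_l\tau(G))\,z^l\in\bZ[z].
\]
This polynomial is additive on direct sums, and its class in $P$ is $[\h(G)]$. Since $N$ is even, taking Euler characteristics gives $T_G(-1)=0$. The module $k$ is of top type, with $T_k=w$.
\end{para}

\begin{lemma}\label{lem:sharp}
Let $e\ge2$, and let $G=G_0\oplus\dots\oplus G_e$ be a graded $Q$-module generated by $G_0$. Assume that the Koszul homology of $G$ is represented by cycles in $G_0\otimes W'$ and in $G_e\otimes W'$. Let $t(z)$ and $s(z)$ count these two parts by exterior degree, and put $y:=\dim G_e\cdot\dim\cL'$. Then there is a $B$-module $G^\sharp$ of top type such that:
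\begin{enumerate}[\rm(1)]
\item $T_{G^\sharp}=t-zs+yw$ in $P$;
\item $T_{G^\sharp}-t$ has nonnegative coefficients, whose sum is at most $2^ny$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\cL'W'=W'$, there is a surjective admissible map $k^y\otimes W'\to G_e\otimes W'$. Let $G^\sharp=G\oplus k^y$ be glued along it. The connecting map $k^y\otimes W'\to\h(G)$ has as its image exactly the second part of $\h(G)$. So $\h(G^\sharp)$ contains the first part of $\h(G)$, and the quotient is the kernel of the connecting map. As $G^\sharp/\fm G^\sharp=G_0\oplus k^y$, the module $G^\sharp$ is of top type. Both assertions follow by counting dimensions.
\end{proof}

Put $P_0:=(1+z)P=\{f\in P:f(-1)=0\}$. This is a free abelian group of rank $d$, generated by $(1+z),\dots,(1+z)^d$.

\begin{proposition}\label{prop:list}
There is a finite set $\mathcal F$ of $B$-modules of top type with the following properties.
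\begin{enumerate}[\rm(1)]
\item Some direct sum $G_*$ of members of $\mathcal F$ satisfies $T_{G_*}=m_0T$, where $m_0\ge1$ is an integer and $T$ is $n$-balanced.
\item Every element of $P_0$ equals $T_G-m_1zw$ for some direct sum $G$ of members of $\mathcal F$ and some integer $m_1\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For $1\le r\le\rho$ and $e\ge2$, choose by \ref{para:pure} a module $G_{r,e}$ with degree sequence
\[
(0,1,\dots,n-r,\ n-r+1+e,\dots,n+e).
\]
It satisfies the hypotheses of Lemma~\ref{lem:sharp}, with $t=\sum_{j\le n-r}\beta_jz^j$, and its component of degree $e$ has dimension $\beta_n$. By \ref{para:pure}, as $e\to\infty$ we have
\[
\beta_j/\beta_0\to\binom{n-r}{j}\quad\text{for } j\le n-r,\qquad\beta_n/\beta_0=O(e^{2r-n-1})\to0 .
\]
Put $F_r:=G_{r,e}^\sharp$ and $F_0:=k$. By Lemma~\ref{lem:sharp}(2), a positive rational multiple $\overline T_r$ of $T_{F_r}$ tends to $(1+z)^{n-r}$.

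The polynomials $(1+z)^{n-r}$ with $0\le r<d$ form a basis of $P_0\otimes_\bZ\bR$. To see this, evaluate them at the $N$th roots of unity other than $-1$ and use the Vandermonde determinant. So $\overline T_0,\dots,\overline T_{d-1}$ form a basis for large $e$. Choose nonnegative rationals $t'_r$ close to $t_r$ for $r\ge d$, and solve
\[
\textstyle\sum_r t'_r\overline T_r\equiv zw\pmod{z^N-1}
\]
for $t'_0,\dots,t'_{d-1}$. The solution is rational. For large $e$ it is close to $(t_0,\dots,t_{d-1})$, and hence positive. By \ref{para:open}, the polynomial $T:=\sum t'_r\overline T_r$ is $n$-balanced. Fix such an $e$. Clearing denominators gives $G_*$, and each of $F_0,\dots,F_{d-1}$ occurs in it.

(2) For $1\le l\le n$, let $C_l:=k[x_1,\dots,x_l]/(x_1,\dots,x_l)^3$, with the other variables acting as zero. It satisfies the hypotheses of Lemma~\ref{lem:sharp} with $e=2$ and $t=(1+z)^{n-l}$. Let $\mathcal F$ consist of the $F_r$ and the $C_l^\sharp$. Let $\Sigma\subseteq P_0$ be the monoid generated by $-zw$ and the classes $T_F$ with $F\in\mathcal F$.

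The relation $T_{G_*}-m_0zw=0$ shows that $\Sigma$ contains $-T_{F_r}$ for $r<d$. Thus $\Sigma$ contains a subgroup of finite index in $P_0$, and so $\Sigma$ is a group. In particular it contains $w$ and $zw$.

Let $(1,h_1,h_2)$ be the Hilbert function of $C_l$. The Euler characteristics of the strands of its Koszul complex give $(1-h_1z+h_2z^2)w=t+z^2s$. Hence
\[
t-zs=z^{-1}\big((1+z)t-w\big)+h_1w-h_2zw .
\]
By Lemma~\ref{lem:sharp}(1), the group $\Sigma$ contains $z^{-1}((1+z)^i-w)$ for $1\le i\le n$. The consecutive differences of these elements are the $(1+z)^i$ with $1\le i<n$. Therefore $\Sigma=P_0$.
\end{proof}

\section{Existence of exact cycles}\label{sec:exact}

The variables $c_J$ act nontrivially on the modules in $\mathcal F$, but they also carry homology of $B$. We add a second set of variables to move the homology of the ring into an ideal that kills these modules.

\begin{para}\label{para:second}
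Let $W'':=\Lambda(k^d)$. Let $\cL''$ be spanned by its $d$ contractions $\partial''_i$ and by multiplication with its top form $e''$. Put
\[
W:=W'\otimes W''=\Lambda(k^{n+d}),\qquad\cL:=\cL'\oplus\cL'',
\]
where all operators act as contractions or multiplications in $\Lambda(k^{n+d})$. The hypotheses of \ref{para:admissible} hold again.

Choose $q\in\{2,3\}$ different from $\chr k$. Let $\Gamma\subset\mathrm{GL}_n(k)$ be the group of monomial matrices whose nonzero entries are $q$th roots of unity. Each $\Lambda^l(k^n)$ is irreducible under $\Gamma$: the vectors $e_I$ afford distinct characters of the diagonal subgroup, and their lines are permuted transitively.

Conjugation by $\gamma\in\Gamma$ preserves the span of the $\partial_i$ and the span of the $e_J$. So it induces an automorphism of $B$. Twisting by this automorphism, we obtain from $G_*$ a module $G_*^\gamma$ of top type with $\tau(G_*^\gamma)=\gamma\tau(G_*)$. Set $G_\Gamma:=\bigoplus_{\gamma\in\Gamma}G_*^\gamma$.
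\end{para}

\begin{proposition}\label{prop:stable}
The subspace $\tau_0:=\tau(G_\Gamma)\otimes W''$ of $Y_0\otimes W$, where $Y_0:=G_\Gamma/\fm G_\Gamma$, is stable of slope $m:=m_0|\Gamma|$.
\end{proposition}

\begin{proof}
We have $[\tau_0]=mT(1+z)^d=mz[W]$. Write $T=\sum T_lz^l$, and let $A,A'$ be as in Definition~\ref{defn:balanced}, with coefficients outside their ranges equal to zero.

Index the basis of $W$ by pairs $(I,I'')$ of subsets. Give the indices positive weights, chosen so that total weight is a total order on pairs which compares first $I''$, then $|I|$, and then $I$. Draw an edge from one pair to another when a basis operator of $\cL$ sends the first basis vector to plus or minus the second.

Let $0\ne S\subsetneq W_{j+1}$. Let $\mathcal S:=\init(S)$ be the set of leading pairs of nonzero elements of $S$, and let $\mathcal S^+$ be the set of ends of edges starting in $\mathcal S$. Each basis operator changes weight by a constant on the basis vectors it does not kill. Hence $\mathcal S^+\subseteq\init(\cL S)$, and
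\begin{equation}\label{eq:neighbours}
|\mathcal S^+|\le\dim\cL S.
\end{equation}
The filtration of $W$ by $(I'',|I|)$ is $\Gamma$-stable, and its quotients are the irreducible representations $\Lambda^l(k^n)$. The associated graded of an intersection lies in the intersection of the associated graded spaces. Applying Lemma~\ref{lem:average} to each quotient therefore gives
\begin{equation}\label{eq:mass}
\dim\big(\tau_0\cap(Y_0\otimes S)\big)\le m\,\mu(\mathcal S),\qquad\text{where }\ \mu(\mathcal S):=\sum_{(I,I'')\in\mathcal S}T_{|I|}\Big/\binom n{|I|}.
\end{equation}
It remains to show that $\mu(\mathcal S)<|\mathcal S^+|$.

For each fixed $I''$, distribute the amount $A_l$ equally over the edges from $|I|=l+1$ to $|I|=l$. Distribute $A'_l$ equally over the edges from $|I|=l$ to $|I|=l+d$. Every edge coming from $\cL'$ receives a positive amount. By Definition~\ref{defn:balanced}, the amount leaving $(I,I'')$ is $T_{|I|}/\binom n{|I|}$, and the amount entering it is $1$. Hence $\mu(\mathcal S)\le|\mathcal S^+|$. If equality holds, then every $\cL'$-edge ending in $\mathcal S^+$ starts in $\mathcal S$.

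Suppose that equality holds. For fixed $I''$, the bipartite graph of $\cL'$-edges from degree $j+1$ to degree $j$ modulo $N$ is connected. Indeed, the sizes of $I$ that occur differ alternately by $1$ and by $d$, and the inclusion graph between any two levels of a Boolean lattice is connected. So there is a nonempty collection $\mathcal I$ of sets $I''$ such that $\mathcal S$ and $\mathcal S^+$ consist of all pairs of the appropriate degrees with $I''\in\mathcal I$. The edges coming from $\cL''$ show that $\mathcal I$ is closed under deleting an element, and under passing from $\emptyset$ to the full set. Thus $\mathcal I$ contains every subset. This contradicts $S\ne W_{j+1}$.
\end{proof}

\begin{theorem}\label{thm:exact}
For every odd $d\ge1$, there is an Artinian Gorenstein local $k$-algebra with an exact cycle of degree $d$ in a Koszul complex.
\end{theorem}

\begin{proof}
For $d=1$, take the Koszul complex on $x$ over $k[x]/(x^2)$, and $\xi=xe_1$. Now let $d\ge3$.

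\emph{Step 1: the initial ring.} Choose $a\ge3$ such that $(x_1,\dots,x_n)^a$ kills every member of $\mathcal F$. It then kills $G_\Gamma$ as well. Put
\[
\cO':=B/(x_1,\dots,x_n)^a,\qquad\cO'':=k[x''_1,\dots,x''_d,c'']/(x''_1,\dots,x''_d,c'')^2 .
\]
Let $\fm''$ be the maximal ideal of $\cO''$, and let $(\cO,\fm):=\cO'\otimes\cO''$. The operator
\[
D:=D'+\sum x''_i\partial''_i+c''e''
\]
has square zero. It equals $\partial+\xi$ on the Koszul complex on the $x_i$ and $x''_i$, where $\xi=\sum c_Je_J+c''e''$ is a cycle of degree $d$.

Let $U'\subseteq\Soc(\cO')$ be spanned by the $c_J$ and the monomials of degree $a-1$ in the $x_i$. We claim that $U'\otimes W'\to\h(\cO')$ is surjective. Give every variable degree one, so that $D'$ is homogeneous. There is no nonzero cycle of internal degree zero. In internal degrees $1,\dots,a-2$, exactness of the Koszul complex of $Q$ shows that each cycle is a boundary modulo $\sum c_J\otimes W'$. In internal degree $a-1$ there is nothing to prove. This gives the claim.

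Similarly, $\h(\cO'')$ is the cokernel of the injection $W''\to\fm''\otimes W''$. Put $U:=U'\otimes\fm''$, which lies in $\fm^2\cap\Soc(\cO)$. By the K\"unneth formula, $U\otimes W\to\h(\cO)$ is surjective, and
\[
z[\h(\cO)]=f\cdot(1+z)^d,\qquad\text{where } f:=z[\h(\cO')](d+1-z^{-1})\in P_0 .
\]

\emph{Step 2: an acyclic module.} By Proposition~\ref{prop:list}(2), write $f=T_G-m_1zw$. Regard $G$ and $G_\Gamma$ as $\cO$-modules killed by $\fm''$. They are still of top type, and their subspaces are $\tau:=\tau(G)\otimes W''$ and $\tau_0$. We have $[\tau]=z[\sigma]$ for $\sigma:=\h(\cO)\oplus W^{m_1}$, which is a quotient of $(U\oplus k^{m_1})\otimes W$.

Apply Propositions~\ref{prop:stable} and \ref{prop:cancel}. For suitable $r$ and $s$, we obtain a module $M:=G\oplus G_\Gamma^r$ and an admissible map
\[
\varphi\colon(M/\fm M)\otimes W\longrightarrow(U\oplus k^s)\otimes W
\]
that induces a bijection $\h(M)\to\h(\cO\oplus k^s)$. Let $R_1:=\cO\oplus k^s\oplus M$ be the module glued along $\varphi$. The long exact sequence gives $\h(R_1)=0$.

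\emph{Step 3: the ring structure.} Let $E$ be the subspace $k^s\oplus M$ of $R_1$. Then $\cO E\subseteq U\oplus E$. Moreover $UE=0$, because $U\subseteq\fm^2$ and $U$ kills $M$. Define a commutative multiplication on $R_1=\cO\oplus E$ by using the module structure when one factor lies in $\cO$, and by setting $E^2=0$.

Associativity for products with at most one factor in $E$ is the module axiom. Products with two or more factors in $E$ vanish in every bracketing, since $(U\oplus E)E=0$. Thus $R_1$ is a finite $\cO$-algebra, local with nilpotent maximal ideal $\fm\oplus E$. The cycle $\xi$ is exact over $R_1$.

\emph{Step 4: the Gorenstein ring.} Put $R_1^\vee:=\Hom_k(R_1,k)$. The trivial extension $R:=R_1\ltimes R_1^\vee$ is an Artinian Gorenstein local ring. Let $\langle p,p'\rangle$ be the coefficient of the top form in $p\wedge p'$, for $p,p'\in W$. For homogeneous $p$ and $|J|$ odd,
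\[
\langle\partial_ip,p'\rangle=-(-1)^{|p|}\langle p,\partial_ip'\rangle,\qquad\langle e_Jp,p'\rangle=(-1)^{|p|}\langle p,e_Jp'\rangle .
\]
So, up to signs, $(R_1^\vee\otimes W,\partial+\xi)$ is the $k$-dual of $(R_1\otimes W,\partial-\xi)$. The latter has no homology by \ref{para:koszul}. Hence $\xi$ is exact over $R$.
\end{proof}

\section{Applications to tensor powers and Betti numbers}\label{sec:app}

\begin{para}\label{para:curves}
Fix positive integers $w_1,\dots,w_c$, called \emph{weights}. By Theorem~\ref{thm:exact}, choose Artinian Gorenstein local $k$-algebras $R_\alpha$, with Koszul complexes $K_\alpha$ and exact cycles $\xi_\alpha$ of degree $2w_\alpha-1$. Then $R:=\bigotimes R_\alpha$ is Artinian Gorenstein local, and $K:=\bigotimes K_\alpha$ is a Koszul complex over it. For $y\in k^c$, consider the $\bZ/2$-graded complex
\[
K_y:=\Big(K,\ \partial+\sum_\alpha y_\alpha\xi_\alpha\Big).
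\]
By the K\"unneth formula and \ref{para:koszul}, it has no homology when $y\ne0$.

By a \emph{curve} we mean a map $\gamma(t)=(\gamma_1t^{w_1},\dots,\gamma_ct^{w_c})$ with $\gamma_\alpha\in k$ not all zero. Let $D_1\colon K_{\rm odd}\to K_{\rm even}$ and $D_0\colon K_{\rm even}\to K_{\rm odd}$ be the two parts of the differential of $K_{\gamma(1)}$. Put $M_\gamma:=\coker D_1$. The maps $D_1$ and $D_0$, taken alternately, form its minimal free resolution. In particular, $M_\gamma$ is not free.
\end{para}

\begin{lemma}\label{lem:sum}
Let $s\ge1$ and $y_1,\dots,y_s\in k^c$. The complex $K_{y_1}\otimes_R\dots\otimes_RK_{y_s}$ has no homology if and only if $y:=y_1+\dots+y_s$ is nonzero.
\end{lemma}

\begin{proof}
Let $e_i^{(j)}$ be the exterior variables of the $j$th factor. The elements $e_i^{(j)}-e_i^{(1)}$, for $j\ge2$, are $\partial$-cycles, and the tensor product is the exterior algebra on them over the first factor $K$. Filter it by the powers of the ideal they generate. This filtration is finite, and its quotients are direct sums of shifts of $K_y$. So there is no homology if $y\ne0$.

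If $y=0$, the filtration shows that the tensor product is a semifree $\bZ/2$-graded DG module over $(K,\partial)$. If it had no homology, it would be contractible. This is impossible: since $\xi_\alpha\in\fm K$, applying $k\otimes_K-$ yields a nonzero space with zero differential.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $\gamma^{(1)},\dots,\gamma^{(s)}$ be curves. The complex $M_{\gamma^{(1)}}\lotimes_R\dots\lotimes_RM_{\gamma^{(s)}}$ has bounded homology if and only if the equation
\[
\gamma^{(1)}(t_1)+\dots+\gamma^{(s)}(t_s)=0
\]
has no nonzero solution $(t_1,\dots,t_s)\in k^s$.
\end{proposition}

\begin{proof}
Regrade $K_{\rm even}$ and $K_{\rm odd}$ to lie in degrees $0$ and $1$. The resolution of $M_\gamma$ is then $K\otimes(k[t^{\pm1}]/tk[t])$, where $t$ has homological degree $-2$, with differential $D_1+tD_0$. So the graded $k$-dual of the tensor product of the $s$ resolutions is a finite free DG module over $k[t_1,\dots,t_s]$. Its fibre at a point of $k^s$ is the $k$-dual of
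\begin{equation}\label{eq:fibre}
(K,\,D_1^{(1)}+t_1D_0^{(1)})\otimes_R\dots\otimes_R(K,\,D_1^{(s)}+t_sD_0^{(s)}).
\end{equation}

For $t\ne0$, conjugation by $e_I\mapsto t^{\lfloor|I|/2\rfloor}e_I$ identifies $(K,D_1+tD_0)$ with $K_{\gamma(t)}$. For $t=0$, the factor is the cone of a map between nonzero free modules with entries in $\fm$. By the long exact sequence and Nakayama's lemma, tensoring with such a cone does not affect whether homology vanishes.

By Lemma~\ref{lem:sum}, at a nonzero point the complex \eqref{eq:fibre} therefore has no homology exactly when $\sum_j\gamma^{(j)}(t_j)\ne0$. Now apply Lemma~\ref{lem:fibres}.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $\Delta\subset\bN^r$ be a finite order ideal containing the unit vectors. Let $\ell$ be the largest coordinate of an element of $\Delta$, and assume that $\chr k=0$ or $\chr k>\ell$. Then there are an Artinian Gorenstein local $k$-algebra $R$ and nonfree $R$-modules $M_1,\dots,M_r$, with minimal free resolutions of period two, such that:
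\begin{enumerate}[\rm(1)]
\item if $a\in\Delta$, then $H_i(\mathbf M^a)=0$ for all $i\ge1$;
\item if $a\notin\Delta$, then $H_i(\mathbf M^a)\ne0$ for infinitely many $i$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use the following consequence of Newton's identities: if $s\le\ell$ and the first $s$ power sums of $s$ elements of $k$ vanish, then all these elements are zero.

Let $\mathcal B$ be the finite set of minimal elements of $\bN^r\setminus\Delta$. Fix $b\in\mathcal B$. Put $J:=\{i:b_i>0\}$, choose $i_0\in J$, and set $g:=\prod_{i\in J}b_i$ and $g_i:=g/b_i$. If $|J|=1$, then $b_{i_0}\ge2$. If $|J|\ge2$, then minimality of $b$ gives $b_i\le\ell$, so each $b_i$ with $i\in J$ is invertible in $k$. In unknowns $t_{ij}$, with $i\in J$ and $1\le j\le a_i$, consider the equations
\begin{align}
\sum_jt_{ij}^{\,\nu g_i}&=0&&(i\in J,\ 1\le\nu<b_i),\label{eq:first}\\
b_{i_0}\sum_jt_{ij}^{\,\nu g}-b_i\sum_jt_{i_0j}^{\,\nu g}&=0&&(i\in J\setminus\{i_0\},\ 1\le\nu\le\ell).\label{eq:second}
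\end{align}

If $a\in\Delta$, this system has only the zero solution. Indeed, $a_i<b_i$ for some $i\in J$, and then \eqref{eq:first} forces $t_{ij}=0$ for all $j$. By \eqref{eq:second}, for every $i'\in J$ the first $\ell$ power sums of the $t_{i'j}^{\,g}$ then vanish. Since $a_{i'}\le\ell$, all unknowns are zero.

If $a\ge b$, there is a nonzero solution. Choose $t_{i1},\dots,t_{ib_i}$ so that their $g_i$th powers are the roots of $X^{b_i}-1$, counted with multiplicity, and set the other unknowns equal to zero. Then \eqref{eq:first} holds by Newton's identities, and \eqref{eq:second} holds because $t_{ij}^{\,g}=1$ for $j\le b_i$.

Introduce one coordinate of $k^c$ for each $b\in\mathcal B$ and each equation of its system, with weight equal to the degree of that equation. Let $R$ be the ring of \ref{para:curves} for these weights. For $b_i>0$, define $\gamma_{i,b}(t)$ as follows. On the coordinates belonging to $b$, it is the contribution of one unknown $t=t_{ij}$ to the left sides of \eqref{eq:first} and \eqref{eq:second}. On all other coordinates it is zero. This is a curve, since $b_i\ge2$ or $|J|\ge2$. Set
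\[
M_i:=\bigoplus_{b\in\mathcal B,\ b_i>0}M_{\gamma_{i,b}} .
\]
The sum is nonempty because $\Delta$ is finite.

The complex $\mathbf M^a$ is a direct sum of derived tensor products of modules $M_{\gamma_{i,b}}$. For each summand, the equation of Proposition~\ref{prop:criterion} splits into the systems above, one for each $b$, each with some exponent $a'\le a$. If $a\notin\Delta$, then $a\ge b$ for some $b\in\mathcal B$. A summand that uses $\gamma_{i,b}$ for all factors $M_i$ with $b_i>0$ then has unbounded homology. This proves (2).

If $a\in\Delta$, then every $a'\le a$ lies in $\Delta$, so $\mathbf M^a$ has bounded homology. We prove (1) by induction on $\sum a_i$, the case $a=0$ being trivial. By the induction hypothesis, $\mathbf M^a\simeq M_i\lotimes_RL$ for some $i$ and some module $L$. The modules $\Tor_j^R(M_i,L)$ are periodic for $j\ge1$, and they vanish for $j\gg0$. Hence they vanish for all $j\ge1$.
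\end{proof}

\begin{corollary}\label{cor:powers}
Let $m\ge2$, and assume that $\chr k=0$ or $\chr k>m$. There are an Artinian Gorenstein local $k$-algebra $R$ and a nonfree $R$-module $M$ such that
\[
\Tor_i^R(M,M^{\otimes j})=0=\Ext^i_R\big(M,(M^{\otimes j})^*\big)\quad\text{for all } i\ge1\text{ and } 0\le j<m.
\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to $\Delta=\{0,\dots,m\}\subset\bN$. This gives the vanishing of Tor. Since $R$ is self-injective, $\Ext^i_R(M,L^*)\cong\Tor_i^R(M,L)^*$ for every module $L$.
\end{proof}

Finally, Avramov \cite[Problem~4.3.3]{Av98} asked whether the Betti sequence of a module over a local ring is eventually nondecreasing; see also \cite{Ra80}. Exact cycles give a negative answer in every characteristic.

\begin{corollary}\label{cor:betti}
For every even $N\ge4$, there is a module over an Artinian Gorenstein local $k$-algebra whose Betti sequence is periodic with least period $N$.
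\end{corollary}

\begin{proof}
Take an exact cycle of degree $N-1$ in a Koszul complex on $n$ elements. Unrolling the $\bZ/N$-graded complex $(K,\partial+\xi)$ gives a minimal free resolution with Betti numbers $\beta_j=\sum_{i\equiv j\ (\mathrm{mod}\ N)}\binom ni$. For a primitive $N$th root of unity $\zeta\in\mathbb C$, we have $\sum_{j=0}^{N-1}\beta_j\zeta^j=(1+\zeta)^n\ne0$. So no proper divisor of $N$ is a period.
\end{proof}

\end{document}
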